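# The Bilinear Hilbert–Carleson Operator with Resonant Polynomial Phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the bilinear Hilbert transform, maximally modulated by all real polynomials of bounded degree without a linear term, from $L^{p_1}\times L^{p_2}$ to $L^p$ for $2<p_1,p_2\le\infty$ and $p<\infty$. This includes the resonant quadratic case left open by Benea, Bernicot, Lie and Vitturi. The proof rests on a $TT^*$ argument in which the stopping times are eliminated by Cramer's rule.

## 1. Introduction

This paper establishes a bilinear form of the Stein–Wainger theorem. For $d\ge2$, let $Y_d=\mathrm{span}_{\mathbb R}\{t^2,\dots,t^d\}$. For Schwartz functions $f,g$ on $\mathbb R$, set
$$\mathcal C_d(f,g)(x)=\sup_{P\in Y_d}\Big|\mathrm{p.v.}\int_{\mathbb R} f(x-t)g(x+t)e^{iP(t)}\frac{dt}{t}\Big|.$$
Benea, Bernicot, Lie and Vitturi [BBLV] bounded the corresponding supremum over the phases $\lambda t^a$, $\lambda\in\mathbb R$, for each $a>0$ other than the *resonant* exponents $a=1,2$. We treat $a=2$, and more generally all of $Y_d$.

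**Theorem 1.1.** *Let $d\ge2$, $2<p_1,p_2\le\infty$ and $1/p=1/p_1+1/p_2>0$. For all Schwartz functions $f,g$,*
$$\|\mathcal C_d(f,g)\|_{p}\le C_{d,p_1,p_2}\|f\|_{p_1}\|g\|_{p_2},\qquad \|\mathcal C_d(f,g)\|_{1,\infty}\le C_d\|f\|_2\|g\|_2 .$$

The resonance comes from a symmetry. For a polynomial $Q$, the second difference
$$D_xQ(t)=Q(x+t)+Q(x-t)-2Q(x)$$
is even in $t$ and vanishes at $t=0$. Hence $\mathcal C_d(e^{iQ}f,e^{iQ}g)=\mathcal C_d(f,g)$ whenever $\deg Q\le d$, and $\mathcal C_2$ is also invariant under cubic modulations.

We do not treat phases with a linear term. Nor do we reach exponents $p_i<2$, which [BBLV] covers for non-resonant monomials.

### 1.1. A More General Theorem

Write $\langle f\rangle_I$ for the mean of $f$ on an interval $I$, and $\langle f\rangle_{r,I}=\langle|f|^r\rangle_I^{1/r}$.

**Theorem 1.2.** *Let $d\ge2$ and $1<s\le2$. For Schwartz functions $f,g$ and bounded, compactly supported $h$,*
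$$\int\mathcal C_d(f,g)\,|h|\le C_{d,s}\int\sup_{I\ni x}\langle f\rangle_{2,I}\langle g\rangle_{2,I}\langle h\rangle_{s,I}\,dx .$$

*Proof of Theorem 1.1.* Let $\mathcal M_rf(x)=\sup_{I\ni x}\langle f\rangle_{r,I}$. The integrand on the right is at most $\mathcal M_2f\,\mathcal M_2g\,\mathcal M_sh$. Taking $s<p'$ gives the strong bound.

For the weak bound, let $\|f\|_2=\|g\|_2=1$, let $H$ be a bounded set of positive measure, and put $\lambda=C|H|^{-1/2}$. For large $C$, the set $H'=\{x\in H:\mathcal M_2f,\mathcal M_2g\le\lambda\}$ has measure at least $|H|/2$. For $h=1_{H'}$ only intervals meeting $H'$ contribute, so
$$\int_{H'}\mathcal C_d(f,g)\lesssim\|\min(\mathcal M_2f,\lambda)\|_3\|\min(\mathcal M_2g,\lambda)\|_3\|\mathcal M_21_H\|_3\lesssim\lambda^{2/3}|H|^{1/3}\lesssim1.\qquad\square$$

### 1.2. Relation to Previous Work

Lacey and Thiele [LT] bounded the bilinear Hilbert transform, and Culiuc, Di Plinio and Ou [CDO] proved sparse bounds for it. Christ, Li, Tao and Thiele [CLTT] allowed a fixed polynomial phase $P(x,t)$, with bounds uniform in its coefficients. In our problem the coefficients are arbitrary measurable functions of $x$.

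For linear singular integrals, Stein and Wainger [SW] bounded the supremum over $Y_d$. Their operator has no modulation symmetry. Linear terms, which restore the symmetry, were included by Lie [Li1, Li2] and Zorin-Kranich [ZK].

The closest result to ours is [BBLV]. Recent work on related operators includes Lie's treatment of quadratically resonant hybrid curves [Li3] and the $L^3$ bound for the trilinear Hilbert transform in [OA]. To our knowledge, no $L^p$ bound was known for $\mathcal C_d$, for any $d\ge2$.

Our starting point is Zhu's work on Carleson operators along the paraboloid [Zh], which builds on Pierce and Yung [PY]. Zhu reads the failure of decay of a $TT^*$ kernel as a linear system and removes a stopping time by Cramer's rule. Sublevel set estimates then reduce matters to finding the kernel of a linear map between spaces of polynomials. We follow this scheme in Section 4. In [Zh], nondegeneracy conditions make the final map injective. Here it has a kernel, which corresponds exactly to the phases $D_xQ$.

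Several other devices are borrowed. Averaging over dyadic grids goes back to Petermichl [Pe], and the recursion in Section 3 follows Lacey [La]. The greedy choice of frequencies is modelled on Carleson [Ca], and the selection by density on Fefferman [Fe] and Lie [Li1]. The splitting into logarithmically many families of trees is Fefferman's.

### 1.3. Outline of the Argument

Replace the supremum by a measurable choice $x\mapsto P_x$. We first show that if a single scale contributes at least $\delta$, then $P_x$ is close to $-D_xQ$, for one polynomial $Q$, on a set of density $\delta^C$.

Iteration attaches to each interval a list of $\delta^{-C}$ phases that controls the operator up to an error $\delta^c$. We project $f$ and $g$ onto functions oscillating like these phases and telescope over $\delta=2^{-j}$.

At step $j$ the phases form $O(j)$ families of almost orthogonal trees. On a tree the operator splits into paraproducts, a square function term and a diagonal term. The first two gain $2^{-cj}$. The diagonal terms are summed over all $j$ at once, using the fact that $D_xQ$ is even.

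**Structure of the paper.** Section 2 collects standard tools, and Section 3 reduces Theorem 1.2 to a local estimate. Section 4 contains the elimination argument, and Section 5 constructs the lists. Section 6 proves the local estimate from two lemmas, which are verified in Section 7.

## 2. Preliminaries

From now on, implicit constants and $C,c>0$ depend only on $d$ and $s$. We write $e(z)=e^{iz}$. The symbol $\|\cdot\|$ denotes an $L^2$ norm or $L^2$ operator norm, and $(\cdot,\cdot)$ is the inner product.

For a dyadic interval $I$, let $\mathbb E_{I,m}$ be conditional expectation on the dyadic intervals of length $2^{-m}|I|$. Let $\mathcal Q$ be the space of real polynomials of degree at most $2d$. For $Q\in\mathcal Q$ and $P=\sum a_mt^m\in Y_{2d}$, put
$$\|Q\|_I=|I|\sup_I|Q'|,\qquad [P]_\ell=\sum|a_m|\ell^m .$$
Note that $\|Q\|_J\le(|J|/|I|)\|Q\|_I$ for $J\subset I$. For any polynomial $\Theta$, let $[\![\Theta]\!]$ be the sum of the absolute values of its coefficients.

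**Lemma 2.1** ([SW, Proposition 2.1], [PY, Lemma 3.3]). *Let $\Theta$ be a real polynomial of degree at most $k$ on a ball $B\subset\mathbb R^m$. With constants depending on $k,m,B$:*

(a) *If $m=1$ and $J\subset B$ is an interval, then $|\int_Je(\Theta)\psi|\lesssim\|\psi\|_{C^1}[\![\Theta']\!]^{-1/k}$.*

(b) $|\{x\in B:|\Theta(x)|\le\lambda\}|\lesssim(\lambda/[\![\Theta]\!])^{1/k}$.

In particular, for $Q\in\mathcal Q$ and intervals $J\subset3I$,
$$\Big|\int_Je(Q)\Big|\lesssim|I|\,\|Q\|_I^{-1/(2d)}.\tag{2.1}$$

**Lemma 2.2.** *Let $u_i$ be supported in an interval $I_i$, with no point in more than $L$ of these intervals. Suppose $|(u_i,u_k)|\le\varepsilon|I_i\cap I_k|/\sqrt{|I_i||I_k|}$ for $i\ne k$. Then*
$$\Big\|\sum z_iu_i\Big\|^2\le\sum|z_i|^2(\|u_i\|^2+\varepsilon L).$$

*Proof.* The off-diagonal terms total at most $\varepsilon\int(\sum|z_i||I_i|^{-1/2}1_{I_i})^2\le\varepsilon L\sum|z_i|^2$. $\square$

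A finite family $\mathcal T$ of dyadic subintervals of $J$ is *convex with top $J$* if $I\in\mathcal T$ and $I\subset I'\subset J$ imply $I'\in\mathcal T$ for dyadic $I'$.

We also use the dyadic Carleson embedding theorem. If $w_I\ge0$ and $\sum_{I\in\mathcal T,I\subset I'}w_I\le\varepsilon|I'|$ for every $I'\in\mathcal T$, then
$$\sum_{I\in\mathcal T}w_I|\langle F\rangle_I|^2\le4\varepsilon\|F\|^2.\tag{2.2}$$

## 3. Reduction to a Local Estimate

Fix a real $\varphi\in C_c^\infty((0,1/2))$ with $\int\varphi=0$ and $\int\varphi^2=1$. For $I=[a,a+\ell)$, let $\varphi_I(u)=\varphi((u-a)/\ell)$, $\psi_I(u)=\varphi'((u-a)/\ell)$, and
$$K_I(u,v)=|I|^{-1}\big(\psi_I(u)\varphi_I(v)-\varphi_I(u)\psi_I(v)\big).$$
This kernel is antisymmetric, is supported in $I\times I$, and has mean zero in each variable. Given a bounded $h$ and a measurable map $x\mapsto P_x\in Y_d$, define
$$\Lambda_I(F,G)=\iint h(x)F(x-t)G(x+t)e(P_x(t))K_I(x-t,x+t)\,dt\,dx .$$
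By Cauchy–Schwarz in $t$,
$$|\Lambda_I(F,G)|\lesssim\langle|h|\rangle_I\|F1_I\|\|G1_I\|.\tag{3.1}$$

**Proposition 3.1.** *Let $\mathcal D$ consist of the dyadic subintervals of $[0,1)$ of length at least $2^{-N}$. Suppose $\|f\|_{L^2[0,1)},\|g\|_{L^2[0,1)},\|h\|_{L^s[0,1)}\le1$. There is a union $\Omega$ of intervals of $\mathcal D$, with $|\Omega|\le1/2$, such that $\mathcal I=\{I\in\mathcal D:I\not\subset\Omega\}$ satisfies*
$$\Big|\sum_{I\in\mathcal I}\Lambda_I(f,g)\Big|\lesssim1 .$$

*Proof of Theorem 1.2.* By continuity in $P$ and monotone convergence, we may restrict the supremum to a finite set. Choose a maximizing $P_x$ measurably and absorb a unimodular factor into $h$.

Let $\rho(z)=\int\varphi(y)\varphi(y+z)\,dy$. This is an even test function with $\rho(0)=1$. If $I$ runs over a partition of $\mathbb R$ into intervals of length $\ell$, the average of $\sum_IK_I(x-t,x+t)$ over translates of the partition is $-2\ell^{-1}\rho'(2t/\ell)$. Integration against $d\ell/\ell$ over $[2^{-k},2^{k+1}]$ gives
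$$\frac{\rho(2^{-k}t)-\rho(2^{k+1}t)}t,$$
which tends to $\mathrm{p.v.}\,1/t$ as $k\to\infty$. It therefore suffices to bound $\sum_I\Lambda_I(f,g)$ uniformly, where $I$ ranges over finitely many consecutive generations of a translated and dilated dyadic grid.

Apply the rescaled proposition to each largest interval $J$, obtaining $\Omega_J\subset J$. Repeat on the maximal intervals in $\Omega_J$. Each application contributes $O(|J|\langle f\rangle_{2,J}\langle g\rangle_{2,J}\langle h\rangle_{s,J})$. The sets $J\setminus\Omega_J$ are disjoint and have measure at least $|J|/2$, so the theorem follows. $\square$

## 4. Oscillatory Integral Bound

Fix an even smooth $\chi:\mathbb R\to[0,1]$ of integral one, supported in $[-1,1]$ and equal to $1$ on $[-1/4,1/4]$. Put
$$T_I(F,G)(x)=|I|^{-1}\int F(x-t)G(x+t)e(P_x(t))\chi(t/|I|)\,dt .$$
Then $|T_I(F,G)|\le|I|^{-1}\|F\|\|G\|$, and
$$\Lambda_I(F,G)=\int_Ih\,\big[T_I(\psi_IF,\varphi_IG)-T_I(\varphi_IF,\psi_IG)\big].\tag{4.1}$$

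**Proposition 4.1.** *There is $C_0=C_0(d)$ with the following property. Let $0<\delta\le1/2$ and $E\subset I$. If $\int_E|T_I(F,G)|>\delta\|F\|\|G\|$ for some $F,G$, then some $Q\in\mathcal Q$ satisfies*
$$\big|\{x\in E:[P_x+D_xQ]_{|I|}\le\delta^{-C_0}\}\big|\ge\delta^{C_0}|I| .$$

*Proof.* Rescale to $I=[0,1)$. Call a set *large* if its measure is at least $\delta^C$, and write $X\approx X'$ if $|X-X'|\le\delta^{-C}$. For polynomials, $\approx$ is meant coefficientwise. The exponent $C$ may increase from line to line, and all variables range over bounded sets.

**Step 1: the $TT^*$ relation.** Use coordinates $u=x-t$, $v=x+t$. For some $\omega$ with $|\omega|\le1_E$, the kernel $k(u,v)=\omega(x)\chi(t)e(P_x(t))$ has operator norm at least $\delta$. Two applications of Cauchy–Schwarz give
$$\delta^4\le\int k(u,v)\overline{k(u',v)}\,\overline{k(u,v')}\,k(u',v')\,du\,du'\,dv\,dv'.$$
Let $x,y,z,w$ be the midpoints of these four pairs, so that $x=y+z-w$. In the variables $(y,z,w,t)$ the phase is
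$$\Theta(t)=P_x(t)-P_y(t+z-w)-P_z(t+w-y)+P_w(t+z-y).$$
By Lemma 2.1(a), $\Theta'(0)\approx0$ on a large set $U\subset E^3$ of triples $(y,z,w)$. Since $P_x'(0)=0$, this reads
$$P_w'(z-y)\approx P_y'(z-w)+P_z'(w-y).\tag{4.2}$$
There is a large set $E_1\subset E$ of points $w$ whose fibres $U_w=\{(y,z):(y,z,w)\in U\}$ are large.

**Step 2: Cramer's rule.** The set of tuples $(w,(y_i,z_i)_{1\le i<d})$ with $w\in E_1$ and all $(y_i,z_i)\in U_w$ is large. The determinant
$$\det\big((z_i-y_i)^m\big)_{1\le i,m<d}$$
is a fixed nonzero polynomial. By Lemma 2.1(b), its modulus is at least $\delta^C$ on a large subset of these tuples. Fix the $y_i,z_i$ so that the corresponding set $E_2\subset E_1$ of points $w$ is large.

For $w\in E_2$, the relations (4.2) at $(y_i,z_i)$ form $d-1$ equations for the $d-1$ coefficients of $P_w'$. Their right sides are *polynomials in $w$* of degree less than $d$. Cramer's rule gives
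$$P_w'(t)\approx\Xi(w,t)=\sum_{m=1}^{d-1}\Xi_m(w)t^m\qquad(w\in E_2)\tag{4.3}$$
as polynomials in $t$, where each $\Xi_m$ is a real polynomial of degree less than $d$.

**Step 3: the kernel.** Let $H(u,v)=\Xi(\frac{u+v}2,\frac{v-u}2)$, so that $H(u,u)=0$. On the large set where $w\in E_2$ and $(y,z)\in U_w$, introduce new variables by
$$w=\tfrac{u+v}2,\qquad y=\tfrac{u+x}2,\qquad z=\tfrac{v+x}2 .$$
The two terms on the right of (4.2) then depend only on $(u,x)$ and $(v,x)$, respectively. After fixing a suitable $x$, we have $H(u,v)\approx q_1(u)+q_2(v)$ on a large set, for some measurable $q_1,q_2$.

By Cauchy–Schwarz, the set of rectangles with all four vertices in this set is large. On it,
$$H(u,v)-H(u',v)-H(u,v')+H(u',v')\approx0 .$$
The left side is a polynomial, so Lemma 2.1(b) gives the same relation coefficientwise. Substituting $u'=0$ and $v'=u$ yields $H(u,v)\approx H(0,v)-H(0,u)$.

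Choose $Q\in\mathcal Q$ with $Q'=-H(0,\cdot)$. Then $\partial_tD_wQ(t)=Q'(w+t)-Q'(w-t)\approx-\Xi(w,t)$. By (4.3), $P_w+D_wQ\approx0$ for $w\in E_2$. $\square$

## 5. Construction of the Exceptional Set

Assume the hypotheses of Proposition 3.1.

**Proposition 5.1.** *There are an integer $A=A(d)\ge1$ and a union $\Omega$ of intervals of $\mathcal D$, with $|\Omega|\le1/2$, for which the following holds. Put $M_j=2^{Aj}$ and $n_j=4Aj$.*

*Each $I\in\mathcal I$ satisfies $\langle f\rangle_{2,I},\langle g\rangle_{2,I},\langle h\rangle_{s,I}\lesssim1$. For each $j\geq0$ it has a set $\mathcal L_j(I)$ of at most $M_j$ labels $\alpha$, each carrying a phase $Q_\alpha\in\mathcal Q$. These sets are empty for $j=0$, and they increase as $j$ grows or $I$ shrinks. For all dyadic $J\subset I$ and $F,G\in L^2(\mathbb R)$,*
$$\Big|\int_Jh\,T_I(F,G)\Big|\lesssim\Big(2^{-j/s'}\|F\|+M_j\max_{\alpha\in\mathcal L_j(I)}\|\mathbb E_{I,n_j}(e(-Q_\alpha)F)\|\Big)\|G\|.\tag{5.1}$$
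*The same holds with $F$ and $G$ exchanged on the right.*

*Proof.* Fix $j\ge1$, and put $\delta=2^{-j}$, $R=\delta^{-C_0}$ and $\sigma=\delta^{C_1}$, where $C_1$ is large.

**Step 1: polynomial phases.** Process $\mathcal D$ in order of decreasing length. At $I$, look for $Q\in\mathcal Q$ and $W\in Y_{2d}$, with $[W]_{|I|}\le R$, such that the points $x\in I$ not yet selected and satisfying
$$[P_x+D_xQ-W]_{|I|}\le\delta$$
form a set of measure at least $\sigma|I|$. Select this set, record the data as $(I_\tau,Q_\tau,W_\tau,E_\tau)$, and repeat as long as possible. The sets $E_\tau$ are disjoint, so $\sum|I_\tau|\le\sigma^{-1}$.

Let $Z_I=I\setminus\bigcup_{I_\tau\supset I}E_\tau$. The ball of radius $R$ in $Y_{2d}$ has a $\delta$-net of size $O((R/\delta)^{2d})$. For large $C_1$, Proposition 4.1 therefore forces
$$\int_{Z_I}|T_I(F,G)|\le\delta\|F\|\|G\|,\tag{5.2}$$
since otherwise another set could have been selected.

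**Step 2: linear phases.** Put $h_\tau=h1_{\{|h|\le1/\delta\}}1_{E_\tau}e(2Q_\tau)$ and $\eta=\sigma\delta^2/R$. For each $\tau$, start with the remainder $r=h_\tau$ and process the intervals $I\subset I_\tau$ of $\mathcal D$ in order of decreasing length.

Whenever $|\int_Jr(x)e(-\xi x)\,dx|>\eta|I|$ for some dyadic $J\subset I$ and $\xi\in\mathbb R$, subtract $z\,e(\xi x)1_J$ from $r$. Here $|z|=\eta$, and $z$ has the argument of that integral. Record a label $\alpha$ of level $j$, with data $(I_\alpha,J_\alpha,\xi_\alpha,z_\alpha)=(I,J,\xi,z)$ and phase
$$Q_\alpha(x)=Q_\tau(x)-\xi x/2 .$$
Each subtraction lowers $\|r\|^2$ by at least $\eta^2|I|$. Thus the procedure stops, and $\sum_\alpha|I_\alpha|\le\eta^{-2}\sum_\tau\|h_\tau\|^2\le(\eta\delta)^{-2}$.

Let $r_{\tau,I}$ be the remainder once $I$ has been processed. On $I$,
$$h_\tau=r_{\tau,I}+\sum_{\alpha\text{ from }\tau,\ I_\alpha\supset I}z_\alpha e(\xi_\alpha x)1_{J_\alpha}.\tag{5.3}$$

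**Step 3: the exceptional set.** Let $\Omega$ be the union of the intervals of $\mathcal D$ on which $|f|^2$, $|g|^2$ or $|h|^s$ has mean greater than $12$, together with the sets
$$\Big\{\sum_\tau1_{I_\tau}>\frac8{\sigma\delta}\Big\},\qquad\Big\{\sum_\alpha1_{I_\alpha}>\frac8{\eta^2\delta^3}\Big\}$$
for every level $j\geq1$. Then $|\Omega|\le\frac14+\frac14\sum_j2^{-j}=\frac12$.

Let $\mathcal L_j(I)$ consist of the labels of level at most $j$ with $I_\alpha\supset I$. For large $A$, we have $R\cdot\#\mathcal L_j(I)\le M_j$ for all $j\geq1$ and $I\in\mathcal I$.

**Step 4: the estimate.** The case $j=0$ is trivial. Let $j\ge1$ and $\|F\|=\|G\|=1$. By (5.2), the pointwise bound on $T_I$, and Hölder's inequality, $Z_I$ contributes $O(\delta^{1/s'})$. The set $\{|h|>1/\delta\}$ contributes $O(\delta^{s-1})$.

For $x\in E_\tau$ and $|t|\le|I|\le|I_\tau|$, we have $P_x(t)=W_\tau(t)-D_xQ_\tau(t)+O(\delta)$. Up to $O(\delta)$, the remaining contribution is therefore
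$$\sum_{I_\tau\supset I}|I|^{-1}\int_J\int h_\tau(x)w_\tau(t)\,(e(-Q_\tau)F)(x-t)\,(e(-Q_\tau)G)(x+t)\,dt\,dx,$$
where $w_\tau(t)=\chi(t/|I|)e(W_\tau(t))$ satisfies $\|\widehat{w_\tau}\|_1\lesssim R$. Insert (5.3).

The kernel $(r_{\tau,I}1_J)(\frac{u+v}2)$ has operator norm $O(\eta|I|)$, by Plancherel. After Fourier expansion of $w_\tau$, the remainders contribute $O(R\eta/(\sigma\delta))=O(\delta)$ in total.

The term with label $\alpha$ pairs $e(-Q_\alpha)F$ with $e(-Q_\alpha)G$ through a bounded multiple of the kernel
$$|I|^{-1}1_{J\cap J_\alpha}(\tfrac{u+v}2)\,w_\tau(\tfrac{v-u}2).$$
In $u$, this kernel has at most two jumps and otherwise has derivative $O(R|I|^{-2})$. Applying $\mathbb E_{I,n_j}$ in $u$ thus changes it by $O(R2^{-n_j/2})$ in Hilbert–Schmidt norm. So the term is
$$O\big(\|\mathbb E_{I,n_j}(e(-Q_\alpha)F)\|+RM_j^{-2}\big).$$
Summing over $\alpha$ gives (5.1). The same argument applies in $v$. $\square$

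On $L^2(I)$, define the orthogonal projections $\Pi_{j,\alpha}F=e(Q_\alpha)\mathbb E_{I,n_j}(e(-Q_\alpha)F)$. Multiplication by $\varphi_I$ or $\psi_I$ commutes with $\mathbb E_{I,n_j}$ up to $O(2^{-n_j})$. Hence (4.1) and (5.1) give
$$|\Lambda_I(F,G)|\lesssim\Big(2^{-j/s'}\|F\|+M_j\max_{\alpha\in\mathcal L_j(I)}\|\Pi_{j,\alpha}F\|\Big)\|G\|\tag{5.4}$$
for $F,G\in L^2(I)$, and symmetrically in $G$.

## 6. Proof of Proposition 3.1

For $I\in\mathcal I$ and $Q\in\mathcal Q$, define $\theta_I^Q\in L^2(I)$ by
$$\Lambda_I(e(Q),e(Q)G)=\int\theta_I^Q\,G .$$
By (3.1), $\|\theta_I^Q\|\lesssim|I|^{1/2}$. The following lemma is proved in Section 7.

**Lemma 6.1.** *Let $Q\in\mathcal Q$, and let $\mathcal T\subset\mathcal I$ be convex with top $J$.*

(a) *For all $m\geq0$, $\ \sum_{I\in\mathcal T}\|\theta^Q_I-\mathbb E_{I,m}\theta^Q_I\|^2\lesssim2^{-cm}|J|$.*

(b) *Let $0<\varepsilon\le1$. Suppose that, for all $I\in\mathcal T$ and dyadic $I'\subset I$,*
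$$\|\theta_I^Q\|\lesssim\varepsilon|I|^{1/2},\qquad\Big|\int_{I'}h\,T_I(e(Q),e(Q))\Big|\lesssim\varepsilon|I| .$$
*Then $\sum_{I\in\mathcal T}\|\theta_I^Q\|^2\lesssim\varepsilon^{1/4}|J|$.*

The lemma also holds with the arguments of $\Lambda_I$ exchanged, on replacing $P_x(t)$ by $P_x(-t)$.

Let each of $u_1,u_2$ be of the form $1_I$, $\theta_I^Q$ or $\theta_I^Q-\mathbb E_{I,k}\theta_I^Q$, or a conjugate of one of these. Approximate both by their images under $\mathbb E_{I,m}$. For any $\tilde Q\in\mathcal Q$, part (a) with $\mathcal T=\{I\}$ and (2.1) give
$$\Big|\int_Iu_1u_2\,e(\tilde Q)\Big|\lesssim|I|\inf_{m\geq0}\big(2^{-cm}+2^m\|\tilde Q\|_I^{-1/(2d)}\big).$$
Together with the trivial bound, this shows that for a fixed $0<\kappa\le1/(2d)$,
$$\Big|\int_Iu_1u_2\,e(\tilde Q)\Big|\lesssim|I|\,\|\tilde Q\|_I^{-\kappa}.\tag{6.1}$$

### 6.1. Notation

Fix $j\ge1$. Write $M=M_j$ and $n=n_j$, so that $2^n=M^4$, and put $\Delta=M^{30/\kappa}$. Define
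$$\gamma_I=\max_{\alpha,\beta\in\mathcal L_j(I)}\min\big(\|Q_\alpha-Q_\beta\|_I,\|Q_\alpha-Q_\beta\|_I^{-\kappa}\big),$$
$$\mu_I=\min(\gamma_I,M^{-30}),\qquad\nu_I=M^{27}\mu_I ,$$
with $\gamma_I=0$ for an empty list.

The intervals of $\mathcal I$ containing a given point carry at most $M$ labels altogether. For each pair of labels, the distance at least halves from one generation to the next. Consequently
$$\sum_{I\in\mathcal I}\mu_I1_I\lesssim jM^{-28},\qquad\sum_{I\in\mathcal I}\nu_I|I|\lesssim j/M.\tag{6.2}$$
Errors of size $O(\nu_I|I|)$ can therefore be summed over both $I$ and $j$.

### 6.2. Projections

On $L^2(I)$, let $S=\sum_{\alpha\in\mathcal L_j(I)}\Pi_{j,\alpha}$. Let $\Phi_j$ be the spectral projection of $S$ onto $[M^{-8},\infty)$, and put $\Phi_0=0$. We suppress the dependence on $I$.

If $u$ is in the range of $\Phi_j$ and $\|u\|\le1$, then
$$u=\sum_{\alpha\in\mathcal L_j(I)}u_\alpha,\qquad u_\alpha\in\operatorname{ran}\Pi_{j,\alpha},\qquad\|u_\alpha\|\le M^4.\tag{6.3}$$
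Indeed, take $u_\alpha=\Pi_{j,\alpha}S^{-1}u$, with $S$ inverted on that range. Then $\sum\|u_\alpha\|^2=(S^{-1}u,u)\le M^8$. Since $\Pi_{j-1,\alpha}\le\Pi_{j,\alpha}$, the representation (6.3) also holds in the range of $\Phi_{j-1}$, using only labels in $\mathcal L_{j-1}(I)$.

The definition and (2.1) give
$$\|\Pi_{j,\alpha}-\Pi_{j,\beta}\|\lesssim\|Q_\alpha-Q_\beta\|_I,\qquad\|\Pi_{j,\alpha}\Pi_{j,\beta}\|\lesssim M^4\|Q_\alpha-Q_\beta\|_I^{-\kappa}.\tag{6.4}$$
We claim that, for $i\in\{j-1,j\}$ and $\alpha\in\mathcal L_i(I)$,
$$\|\Pi_{i,\alpha}(1-\Phi_i)\|\lesssim\min(M^{-4},M^5\gamma_I)\le\nu_I/M.\tag{6.5}$$

It suffices to treat $i=j$, since $M_{j-1}\sim M_j$ and $\gamma_I$ increases with $j$. Put $X=\Pi_{j,\alpha}(1-\Phi_j)$. The first bound follows from $X^*X\le S(1-\Phi_j)\le M^{-8}$. For the second, (6.4) gives $\Pi_{j,\alpha}S=k\Pi_{j,\alpha}+O(M^5\gamma_I)$, where $k\ge1$ counts the $\beta$ with $\|Q_\alpha-Q_\beta\|_I\le1$. Hence
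$$kX=XS(1-\Phi_j)+O(M^5\gamma_I).$$
The first term on the right has norm at most $M^{-8}\|X\|$ and can be absorbed. This proves (6.5).

By (5.4) and (6.5), $\Lambda_I(\Phi_jf,\Phi_jg)\to\Lambda_I(f,g)$. Thus
$$\Lambda_I(f,g)=\sum_{j\ge1}\big[\Lambda_I(\Phi_jf,\Phi_jg)-\Lambda_I(\Phi_{j-1}f,\Phi_{j-1}g)\big].\tag{6.6}$$

### 6.3. Trees

Join $\alpha,\beta\in\mathcal L_j(I)$ if $\|Q_\alpha-Q_\beta\|_I\le\Delta$. Call the connected components $\Gamma$ *clusters*, and the pairs $(I,\Gamma)$ *nodes*. A cluster has diameter at most $M\Delta$. Labels in different clusters satisfy
$$\|Q_\alpha-Q_\beta\|_I^{-\kappa}\le\mu_I.\tag{6.7}$$
If $I'\subset I$, each cluster at $I$ is contained in a unique cluster at $I'$.

A cluster is *old* if it meets $\mathcal L_{j-1}(I)$, and *new* otherwise. The *type* of a node consists of this information and the integer $\lfloor\log_2\#\Gamma\rfloor$. There are $O(j)$ types.

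Link $(I,\Gamma)$ to $(\hat I,\hat\Gamma)$ if $\hat I$ is the parent of $I$, $\hat\Gamma\subset\Gamma$, and the types agree. At most one $\hat\Gamma$ qualifies, since two would make $\#\Gamma$ too large. The nodes therefore split into rooted trees.

For each tree $\mathcal T$, choose a label in its root cluster, of level less than $j$ if the tree is old. Call its phase $Q_{\mathcal T}$. Every cluster of $\mathcal T$ contains this label, so we can identify $\mathcal T$ with a convex family of intervals.

Suppose $(I,\Gamma)$ and $(I',\Gamma')$ have the same type, lie in different trees, and $I'\subset I$. Then
$$\|Q_\alpha-Q_\beta\|_{I'}>\Delta\qquad(\alpha\in\Gamma,\ \beta\in\Gamma').\tag{6.8}$$
Otherwise $\Gamma\subset\Gamma'$. All intermediate nodes would then have the same type, and the two trees would coincide.

For a node $(I,\Gamma)$ of $\mathcal T$, write $Q_\Gamma=Q_{\mathcal T}$ and
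$$e_\Gamma=e(Q_\Gamma)1_I,\qquad a_\Gamma=\langle e(-Q_\Gamma)f\rangle_I,\qquad b_\Gamma=\langle e(-Q_\Gamma)g\rangle_I .$$
Decompose $f1_I=f^{\rm old}+f^{\rm new}+f^*$, where
$$f^{\rm old}=\sum_{\Gamma\text{ old}}a_\Gamma e_\Gamma,\qquad f^{\rm new}=\sum_{\Gamma\text{ new}}a_\Gamma e_\Gamma .$$
Decompose $g1_I$ in the same way. By (2.1), (6.7) and Lemma 2.2, all these pieces have norm $O(|I|^{1/2})$. For $i\in\{j-1,j\}$, put $F_i=\Phi_if^*$ and $G_i=\Phi_ig^*$.

The second lemma proved in Section 7 is the following.

**Lemma 6.2.** (a) *There are functions $f_{\mathcal T}$ with $\sum_{\mathcal T}\|f_{\mathcal T}\|^2\lesssim j$ such that $\mathbb E_{I,m}f_{\mathcal T}=\mathbb E_{I,m}(e(-Q_{\mathcal T})f)$ on $I$, whenever $I\in\mathcal T$ and $0\le m\le n$.*

(b) *For $i\in\{j-1,j\}$, $\ \sum_{I\in\mathcal I}\|F_i\|^2\lesssim j^2$.*

*The same statements hold for $g$.*

### 6.4. Summation

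By (6.3)–(6.5) and (6.7), up to errors of norm $O(\nu_I|I|^{1/2})$,
$$\Phi_jf=f^{\rm old}+f^{\rm new}+F_j,\qquad\Phi_{j-1}f=f^{\rm old}+F_{j-1},$$
and likewise for $g$. For $\Gamma\ne\Gamma'$, (6.1) gives $|\Lambda_I(e_\Gamma,e_{\Gamma'})|\lesssim\mu_I|I|$. The $j$th term of (6.6) is therefore $\Sigma_1+\Sigma_2+\Sigma_3+\Sigma_4+O(\nu_I|I|)$, where
$$\begin{aligned}
\Sigma_1&=\Lambda_I(F_j-F_{j-1},G_j)+\Lambda_I(F_{j-1},G_j-G_{j-1}),\\
\Sigma_2&=\Lambda_I(f^{\rm new},G_j)+\Lambda_I(F_j,g^{\rm new}),\\
\Sigma_3&=\Lambda_I(f^{\rm old},G_j-G_{j-1})+\Lambda_I(F_j-F_{j-1},g^{\rm old}),\\
\Sigma_4&=\sum_{\Gamma\text{ new}}a_\Gamma b_\Gamma\Lambda_I(e_\Gamma,e_\Gamma).
\end{aligned}$$
In $\Sigma_1,\Sigma_2,\Sigma_3$ we treat the first summand; the second is handled in the same way.

**The term $\Sigma_1$.** We have $F_j-F_{j-1}=(1-\Phi_{j-1})f^*-(1-\Phi_j)f^*$. So (6.5) gives
$$\|\Pi_{j-1,\alpha}(F_j-F_{j-1})\|\lesssim M^{-1}\nu_I|I|^{1/2}\qquad(\alpha\in\mathcal L_{j-1}(I)),\tag{6.9}$$
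and the same holds for $G_j-G_{j-1}$. Apply (5.4) at level $j-1$, followed by Lemma 6.2(b) and (6.2). This gives $\sum_I|\Sigma_1|\lesssim j^22^{-cj}$.

**The term $\Sigma_2$.** Write $\Lambda_I(f^{\rm new},G_j)=\int\Psi_IG_j$, where
$$\Psi_I=\sum_{\Gamma\text{ new}}a_\Gamma\,\theta_I^{Q_\Gamma}e(-Q_\Gamma).$$
By (6.1) and (6.7),
$$\|\Psi_I\|^2\le\sum_{\Gamma\text{ new}}|a_\Gamma|^2\|\theta_I^{Q_\Gamma}\|^2+O(\nu_I|I|).$$

If $I$ belongs to a new tree $\mathcal T$, then $\|Q_{\mathcal T}-Q_\alpha\|_I>\Delta$ for all $\alpha\in\mathcal L_{j-1}(I)$. By (2.1),
$$\big\|\mathbb E_{I,n_{j-1}}\big(e(Q_{\mathcal T}-Q_\alpha)1_{3I}\big)\big\|\lesssim M^{-26}|I|^{1/2}.$$
Thus (5.1) and (5.4), at level $j-1$, verify the hypotheses of Lemma 6.1(b) with $\varepsilon=2^{-j/s'}$.

Apply that lemma to the part of $\mathcal T$ below each of its intervals. Since $a_\Gamma=\langle f_{\mathcal T}\rangle_I$, the embedding (2.2) and Lemma 6.2(a) give
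$$\sum_I\|\Psi_I\|^2\lesssim2^{-cj}\sum_{\mathcal T}\|f_{\mathcal T}\|^2+j/M\lesssim j2^{-cj}.$$
Cauchy–Schwarz and Lemma 6.2(b) yield $\sum_I|\Sigma_2|\lesssim j^22^{-cj}$.

**The term $\Sigma_3$.** For old $\Gamma$, the chosen label lies in $\mathcal L_{j-1}(I)$. By (6.9), we may replace each $\theta_I^{Q_\Gamma}$ by $(1-\mathbb E_{I,n_{j-1}})\theta_I^{Q_\Gamma}$, at total cost $O(\nu_I|I|)$. The argument for $\Sigma_2$ now applies, with Lemma 6.1(a) in place of (b). Hence $\sum_I|\Sigma_3|\lesssim j^22^{-cj}$.

**The term $\Sigma_4$.** Fix $I$, and consider the unit vectors $|I|^{-1/2}e_\Gamma$ for the new clusters of *all* levels. At most $M_j$ of them have level at most $j$. One of level $j$ has inner product $O(M_j^{-30})$ with each other one of level at most $j$, because their labels lie in different clusters of $\mathcal L_j(I)$. The off-diagonal entries of the Gram matrix thus have bounded absolute sum. Hence
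$$\sum_j\sum_{\Gamma\text{ new}}|a_\Gamma b_\Gamma|\lesssim\langle f\rangle_{2,I}\langle g\rangle_{2,I}\lesssim1 .$$

Let $o_I(x)=[P_x^{\rm odd}]_{|I|}$, where $P_x^{\rm odd}$ is the odd part of $P_x$. This is also the odd part of $P_x+D_xQ$, for every $Q$. Since $K_I(x-t,x+t)$ is odd in $t$, cancellation for $o_I\le1$ and Lemma 2.1(a) for $o_I>1$ give
$$|\Lambda_I(e(Q),e(Q))|\lesssim\int_I|h|\min\big(o_I,o_I^{-1/(2d)}\big),$$
uniformly in $Q$. For fixed $x$, the numbers $o_I(x)$ decrease by a factor of at least $4$ per generation. Therefore
$$\sum_I\sum_j|\Sigma_4|\lesssim\int_0^1|h|\le1 .$$

Summing these estimates in (6.6) proves Proposition 3.1, subject to Lemmas 6.1 and 6.2.

## 7. Proof of Lemmas 6.1 and 6.2

### 7.1. Proof of Lemma 6.1

Put $\tilde P_x=P_x+D_xQ\in Y_{2d}$, $\tilde h=h\,e(2Q)$ and $r_I(x)=[\tilde P_x]_{|I|}$. Then
$$\theta_I^Q(v)=\int K_I(2x-v,v)\,\tilde h(x)\,e(\tilde P_x(v-x))\,dx .$$
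Define
$$m_I(x)=|I|^{-1}\int e(\tilde P_x(t))\chi(t/|I|)\,dt,\qquad H_I=\tilde h\,m_I1_I=h\,T_I(e(Q),e(Q))1_I .$$
Since $\int\chi=1$, Lemma 2.1(a) gives
$$|m_I-1_{\{r_I\le1\}}|\lesssim\min\big(r_I,r_I^{-1/(2d)}\big).\tag{7.1}$$
Split $\theta_I^Q=\theta_I^0+\theta_I^1$, where $\theta_I^0(v)=\int K_I(2x-v,v)H_I(x)\,dx$.

**Step 1: the smooth part.** Suppose $|\int_{I'}H_I|\lesssim\varepsilon|I|$ for all $I\in\mathcal T$ and dyadic $I'\subset I$. This always holds with $\varepsilon=1$.

Let $H_k$ be the sum of the $H_I$ with $I\in\mathcal T$ and $|I|=2^{-k}|J|$, and write $\mathbb E_k=\mathbb E_{J,k}$. The numbers $r_I(x)$ decrease geometrically as $I$ shrinks. Hence (7.1) and convexity give $\sum_{k\geq0}|H_k-H_{k+1}|\lesssim|h|1_J$.

For $m\ge1$, both $\mathbb E_{k+m}H_k$ and $\mathbb E_{k+m}H_{k+m}$ are pointwise $O(2^m\varepsilon)$. Therefore
$$\begin{aligned}
\sum_{k\ge0}\|(\mathbb E_{k+m}-\mathbb E_k)H_k\|^2
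&=\sum_{k\ge0}\big(\|\mathbb E_{k+m}H_k\|^2-\|\mathbb E_kH_k\|^2\big)\\
&\le\sum_{k\ge0}\big(\|\mathbb E_{k+m}H_k\|^2-\|\mathbb E_{k+m}H_{k+m}\|^2\big)\\
&\lesssim2^m\varepsilon\sum_{k\ge0}\|H_k-H_{k+m}\|_1\lesssim m2^m\varepsilon|J| .
\end{aligned}$$
By Minkowski's inequality, the numbers $\beta_I=\sum_{m\ge1}2^{-m}\|(\mathbb E_{I,m}-\mathbb E_{I,0})H_I\|$ satisfy
$$\sum_{I\in\mathcal T}\beta_I^2\lesssim\varepsilon|J|.\tag{7.2}$$
Applied to the family $\{I\}$, this also gives $\beta_I^2\lesssim\varepsilon|I|$.

The function $x\mapsto K_I(2x-v,v)$ and its derivative in $v$ are smooth at scale $|I|$ and have mean zero on $I$. Expanding them in martingale differences shows that $|\theta^0_I|+|I||(\theta_I^0)'|\lesssim|I|^{-1/2}\beta_I$. Hence
$$\|\theta_I^0\|\lesssim\beta_I,\qquad\|\theta_I^0-\mathbb E_{I,m}\theta_I^0\|\lesssim2^{-m}\beta_I.\tag{7.3}$$

**Step 2: the oscillatory part.** For $r\in2^{\mathbb Z}$, let $E_{I,r}=\{x\in I:r\le r_I(x)<2r\}$. Then $\theta_I^1=\sum_r\theta_{I,r}$, where
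$$\theta_{I,r}(v)=\int_{E_{I,r}}K_I(2x-v,v)\,\tilde h(x)\big[e(\tilde P_x(v-x))-m_I(x)\big]dx .$$
Rescale temporarily to $I=[0,1)$, and put $w_r=\int_{E_{I,r}}|h|\lesssim1$. Direct estimates give
$$|\theta_{I,r}|\lesssim\min(1,r)w_r,\qquad|\theta_{I,r}'|\lesssim r .$$

For $r\ge1$ we also have $\|\theta_{I,r}\|\lesssim r^{-c}$, by the argument of [SW]. Indeed, the part containing $m_I$ is covered by (7.1). For the other part, consider
$$VF(v)=\int_{E_{I,r}}K_I(2x-v,v)e(\tilde P_x(v-x))F(x)\,dx .$$
The kernel of $V^*V$ is an integral in $v$ with phase $\tilde P_x(v-x)-\tilde P_y(v-y)$. The derivative of this phase at $v=y$ is $\tilde P_x'(y-x)$. By Lemma 2.1(a), the kernel is
$$O\big(\min(1,|\tilde P_x'(y-x)|^{-1/(2d)})\big).$$
By Lemma 2.1(b) in $y$, its Hilbert–Schmidt norm is $O(r^{-c})$. Interpolation with the trivial $L^1\to L^2$ bound gives $\|V\|_{L^s\to L^2}\lesssim r^{-c}$, as required.

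Put $\omega_r=\min(r,r^{-c})$. We have shown that $\|\theta_{I,r}\|\lesssim\min(\omega_r,w_r)\le\omega_r^{1/3}w_r^{2/3}$. Hölder's inequality gives $\|\theta_I^1\|^{3/2}\lesssim\sum_r\omega_r^{1/4}w_r$. Also,
$$\|\theta_I^1-\mathbb E_{I,m}\theta_I^1\|\lesssim\sum_r\min(r2^{-m},r^{-c})\lesssim2^{-c'm}.$$

For fixed $r$, the sets $E_{I,r}$ are disjoint as $I$ varies. Undoing the scaling, we obtain
$$\sum_{I\in\mathcal T}|I|\big(|I|^{-1/2}\|\theta_I^1\|\big)^{3/2}\lesssim\int_J|h|\lesssim|J|,\qquad\|\theta_I^1-\mathbb E_{I,m}\theta_I^1\|\lesssim2^{-c'm}|I|^{1/2}.\tag{7.4}$$

**Step 3: conclusion.** The two bounds in (7.4) give $\sum_I\|\theta_I^1-\mathbb E_{I,m}\theta_I^1\|^2\lesssim2^{-c'm/2}|J|$. Together with (7.2) and (7.3) for $\varepsilon=1$, this proves (a).

Under the hypotheses of (b), $\|\theta_I^1\|\le\|\theta_I^Q\|+\|\theta_I^0\|\lesssim\varepsilon^{1/2}|I|^{1/2}$. The first bound in (7.4) then gives $\sum_I\|\theta_I^1\|^2\lesssim\varepsilon^{1/4}|J|$. With (7.2) and (7.3), this proves (b). $\square$

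### 7.2. Proof of Lemma 6.2

**Part (a).** For $x$ in the top of $\mathcal T$, let $I(x)$ be the smallest interval of $\mathcal T$ containing $x$. Let $J(x)\ni x$ be the dyadic interval of length $2^{-n}|I(x)|$. By convexity, the intervals $J(x)$ partition the top.

Let $f_{\mathcal T}$ be the conditional expectation of $e(-Q_{\mathcal T})f$ on this partition, extended by zero. It has the required averages, and
$$\|f_{\mathcal T}\|^2=\sum_J|(f,u_{\mathcal T,J})|^2,\qquad u_{\mathcal T,J}=|J|^{-1/2}e(Q_{\mathcal T})1_J .$$

Fix a type. By (6.8), trees of this type with overlapping tops have distinct chosen labels. So the supports of the $u_{\mathcal T,J}$ have overlap at most $M$. If $J\subset J'$ come from different trees, then (6.8) and (2.1) give
$$\Big|\int_Je(Q_{\mathcal T}-Q_{\mathcal T'})\Big|\lesssim2^n|J|\Delta^{-\kappa}=M^{-26}|J| .$$
Lemma 2.2 and duality give $\sum\|f_{\mathcal T}\|^2\lesssim1$ for each of the $O(j)$ types.

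**Part (b).** Write $z_I=\|F_i\|=(f^*,u_I)$, with $u_I\in\operatorname{ran}\Phi_i$ and $\|u_I\|\le1$. Group the terms of (6.3) by cluster, so that $u_I=\sum_\Gamma u_{I,\Gamma}$. By (6.4) and (6.7),
$$\sum_\Gamma\|u_{I,\Gamma}\|^2\le1+O(M^{14}\mu_I)\lesssim1 .$$

Let $v_{I,\Gamma}$ be the component of $u_{I,\Gamma}$ orthogonal to $e_\Gamma$. Then $(f-a_\Gamma e_\Gamma,u_{I,\Gamma})=(f,v_{I,\Gamma})$. Estimating the cross terms $(e_{\Gamma'},u_{I,\Gamma})$ by (6.4) and (6.7), we obtain
$$z_I=\sum_\Gamma(f,v_{I,\Gamma})+O(\nu_I|I|^{1/2}),\qquad\sum_\Gamma\|v_{I,\Gamma}\|^2\lesssim1.\tag{7.5}$$
Moreover,
$$v_{I,\Gamma}=\sum_{\alpha\in\Gamma}e(Q_\alpha)\phi_\alpha,\qquad\|\phi_\alpha\|\lesssim M^4,\qquad|\phi_\alpha|\lesssim M^6|I|^{-1/2},\tag{7.6}$$
where each $\phi_\alpha$ is constant on dyadic intervals of length $2^{-n}|I|$.

*Case A: $\gamma_I<M^{-30}$.* Here $\gamma_I=\mu_I$, and labels at distance at most $\Delta$ are at distance at most $\mu_I$. So every cluster has diameter at most $M\mu_I$.

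By (6.4) and (7.6), applying $\mathbb E_{I,n}$ changes the mean zero function $e(-Q_\Gamma)v_{I,\Gamma}$ by $O(M^6\mu_I)$ in norm. Thus (7.5) gives
$$z_I^2\lesssim\sum_{\mathcal T\ni I}\|1_I(\mathbb E_{I,n}-\mathbb E_{I,0})f_{\mathcal T}\|^2+\nu_I^2|I| .$$
Each martingale difference of $f_{\mathcal T}$ occurs for at most $n$ intervals $I$. By part (a) and (6.2), these intervals contribute $O(nj)=O(j^2)$ to $\sum z_I^2$.

*Case B: $\gamma_I\ge M^{-30}$.* By (6.2), each point lies in $O(jM^2)$ such intervals, which carry $O(jM^3)$ nodes. Let $Z^2=\sum z_I^2$ over these intervals. By (7.5) and (6.2),
$$Z^2\le\Big\|\sum_{(I,\Gamma)}z_Iv_{I,\Gamma}\Big\|+O(Z).\tag{7.7}$$

Choose an integer $n'=O(j)$ with $2^{n'}\ge M^{20}\Delta$. Split the nodes into $O(j^2)$ families, according to type and the residue of $\log_2|I|$ modulo $n'$. For distinct nodes in one family, with $I'\subset I$, we claim that
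$$|(v_{I,\Gamma},v_{I',\Gamma'})|\lesssim M^{-12}(|I'|/|I|)^{1/2}.\tag{7.8}$$

If the nodes lie in different trees, expand both functions by (7.6). There are at most $M^2$ pairs of labels. For each pair, the product of amplitudes is $O(M^{12}(|I||I'|)^{-1/2})$ and is constant on each of $M^4$ subintervals of $I'$. By (6.8) and (2.1), each oscillatory integral is $O(M^{-30}|I'|)$. This gives (7.8).

If the nodes lie in the same tree $\mathcal T$, then $|I'|\le2^{-n'}|I|$. Since $\Gamma$ has diameter at most $M\Delta$, (7.6) shows that $e(-Q_{\mathcal T})v_{I,\Gamma}$ varies on $I'$ by
$$O\big(M^7|I|^{-1/2}\cdot M\Delta2^{-n'}\big)=O\big(M^{-12}|I|^{-1/2}\big).$$
The function $e(-Q_{\mathcal T})v_{I',\Gamma'}$ has mean zero and $L^1$ norm $O(|I'|^{1/2})$. So (7.8) holds here too.

Apply Lemma 2.2 in each family and Cauchy–Schwarz over the families. With (7.5), this gives
$$\Big\|\sum_{(I,\Gamma)}z_Iv_{I,\Gamma}\Big\|^2\lesssim j^2\sum_{(I,\Gamma)}z_I^2\big(\|v_{I,\Gamma}\|^2+jM^{-9}\big)\lesssim j^2Z^2 .$$
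By (7.7), $Z\lesssim j$. This proves Lemma 6.2 and completes the proofs of Theorems 1.1 and 1.2. $\square$
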